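\documentclass[]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}

\begin{document}

\title[Stable hyperelliptic families of all genera]{\bf Finiteness of stable
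hyperelliptic families of all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G30, 14H10, 14G40, 11C08}

\keywords{Hyperelliptic curves, discriminant, Weierstrass equation,
stable reduction, Shafarevich conjecture}

\begin{abstract}
Let $S$ be an integral affine scheme, finitely presented and faithfully flat
over the ring of all algebraic integers. We prove that $S$ carries only
finitely many non-isotrivial stable hyperelliptic curves that are smooth in
characteristic zero, all genera taken together. In particular, the
non-isotrivial global Weierstrass equations over $S$ with invertible
discriminant have bounded genus. We also prove that the root discriminant of
an irreducible non-isotrivial binary form over $S$, separable in characteristic
zero, grows at least as a fixed power of its degree.
\end{abstract}
\maketitle

Consider a Weierstrass equation of genus $g\ge 2$,
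\begin{equation}\label{eq:W}
y^2+Q(x)y=P(x),
\end{equation}
with coefficients in a ring $R$ and with invertible discriminant. If $R$ is the
ring of integers of a number field of class number prime to $2(2g+1)$, then by
a theorem of Liu \cite{Liu} every hyperelliptic curve of genus $g$ with
everywhere good reduction has such an equation. One would like to know how
many such curves a given ring can carry.

When the genus is fixed, finiteness is classical. Over number fields it is due
to Shafarevich and Parshin (see \cite{vK} for an effective version), and for
non-isotrivial curves over function fields to Parshin \cite{Par} and Arakelov
\cite{Ara}. These theorems do not bound the genus. Over a number field, such a
bound is closely related to the open question whether the root discriminant
$|\disc f|^{1/n}$ of an irreducible polynomial $f\in\Z[x]$ tends to infinity
with its degree $n$ (see \cite{Odl}, \cite{Sim}). Minkowski's inequality only
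bounds this quantity from below by a constant (see \cite{EG}).

We settle both questions for non-isotrivial families, over finitely generated
rings of any dimension. It turns out that good reduction can be weakened to
stable reduction, with no restriction on the set of bad primes, and that
arbitrary extensions of the field of constants can be allowed. So let $\Zb$ be
the ring of all algebraic integers, and let $S=\Spec R$ be integral, finitely
presented and faithfully flat over $\Zb$. A typical example is
$R=\Zb[s,1/s(1-s)]$.

\begin{theorem}[See Theorem \ref{main}]\label{intro1}
Consider the non-isotrivial stable curves over $S$, of any genus $g\ge 2$, that
are smooth over $S_{\Qb}$.
\begin{enumerate}[{\rm (1)}]
\item Only finitely many of them are hyperelliptic, up to isomorphism of the
generic fibers.
\item There is a constant $c$, depending only on $S$, such that $g\le c\,d^{12}$
whenever the geometric generic fiber is a Galois cover of $\PP^1$ of degree $d$.
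\end{enumerate}
\end{theorem}

The theorem is arithmetic in nature, and the proof uses all primes at once.
Part (1) becomes false if we invert the single prime $2$. It also becomes false
if we allow isotrivial curves, or singular fibers in characteristic zero
(see \S~\ref{examples}).

\begin{theorem}[See Theorem \ref{forms}]\label{intro2}
There is a constant $c>0$, depending only on $S$, with the following property.
Let $f$ be a non-isotrivial binary form of degree $n$ over $R$ whose
discriminant divides a positive integer $N$. If $f$ is irreducible over
$\Frac(R)$, or if $N=1$, then
$$N^{1/n}\ge c\,n^{1/44}.$$
\end{theorem}

A power of $n$ is the correct order of growth (Example~\ref{dickson}), although
we have not optimized the exponents. Our method differentiates along the base.
It gives no information on isotrivial objects, and the two questions remain
open over rings of integers. The closest earlier results that we know of
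concern the iterates of a fixed post-critically finite map, for which wild
ramification is studied in \cite{AHM} and \cite{B+}.
\medskip

Both theorems are deduced from a bound on the number $n$ of points that can move
on $\PP^1$, without colliding, over a finite \'etale cover of a fixed curve
(Theorem~\ref{config}). The bound depends only on the denominators of the
logarithmic derivatives of the cross-ratios. For the Weierstrass points of a
stable hyperelliptic curve, these denominators divide $2$
(Lemma~\ref{integral}). When the denominators are bounded, the argument runs as
follows.
\begin{enumerate}[{\rm (a)}]
\item The minors of order $k$ of the Kodaira--Spencer matrix have archimedean
size at most $c^kk^{-k/9}$ on average (Proposition~\ref{small}). By the product
formula, the rank of this matrix is bounded.
\item By the Arakelov inequality, the cross-ratios then have mean normalized
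degree $O(1/n)$.
\item By the product formula again, the normalized degree of a non-constant
cross-ratio is bounded from below.
\end{enumerate}
The main new ingredient is the estimate in (a). The use of the
Kodaira--Spencer determinant to bound a height goes back to Arakelov
\cite{Ara}, and the refinement by the rank that we need in (b) can be found in
\cite{Pet}. The pairing of close points in the proof of (a) is suggested by the
estimates for the two-dimensional Coulomb gas in \cite{GP}.
\medskip

\noindent{\bf Settings} We fix an embedding $\Qb\subset\C$ and we write
$R=R_0\otimes_{\cO_K}\Zb$. Here $K$ is a number field, and $R_0$ is a finitely
generated domain over $\cO_K$ such that $S_0=\Spec R_0\to\Spec\cO_K$ is
surjective with geometrically irreducible generic fiber. We suppose that this
fiber has positive dimension, as there is nothing to prove otherwise. These
properties are preserved when $K$ is enlarged. A curve over $S$ is
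\emph{isotrivial} if its geometric generic fiber can be defined over $\Qb$. A
separable binary form is \emph{isotrivial} if all the cross-ratios
$$[a,a';b,b']=\frac{(a-b)(a'-b')}{(a-b')(a'-b)}$$
of four distinct roots belong to $\Qb$. We write $dA$ for the Lebesgue measure
on $\C$, and $\partial\log u$ for $\partial u/u$.

\begin{section}{Test curves}\label{test}

In this section we replace $S$ by a curve, and we prove the form of the product
formula that will be used later.

\begin{definition}
A \emph{test curve} over $K$ is a triple $(B,o,t)$, where $B$ is a smooth affine
geometrically connected curve over $K$, $o\in B(K)$, and $t:B\to\mathbb A^1_K$ is
an \'etale morphism with $t(o)=0$, such that the Taylor expansion at $o$ maps
$\cO(B)$ into $\cO_K[[t]]\otimes_{\cO_K}K$.
\end{definition}

Let $\bar B$ be the smooth completion of $B$, and let $\Omega_{\bar B}(\log)$ be
the sheaf of differentials with at most simple poles on $\bar B\setminus B$.
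Choose $\rho\in(0,1]$ such that, for each embedding $\sigma:K\to\C$, the function
$t$ has a holomorphic section $\{|t|<2\rho\}\to B_\sigma(\C)$ through $o$. Put
$$\chi=\deg\Omega_{\bar B}(\log),\qquad
\beta=\chi\Big(\frac12+\log\frac1\rho\Big).$$
A test curve remains a test curve, with the same $\chi$, $\rho$ and $\beta$, over
any finite extension of $K$.

\begin{proposition}\label{exists}
After enlarging $K$, there exist a smooth dense open subset $U$ of $(S_0)_K$, a
test curve $(B,o,t)$ and a morphism $B\to U$ such that
\begin{enumerate}[{\rm (a)}]
\item $\pi_1(B(\C))\to\pi_1(U(\C))$ is surjective;
\item the Taylor expansion at $o$ maps $R_0$ into $\cO_K[[t]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $U$ with a finite \'etale morphism onto an open subset $V$ of an affine
space. The closure in $S_0$ of $(S_0)_K\setminus U$ has fibers of smaller
dimension than those of $S_0$, so its complement is still surjective over
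$\Spec\cO_K$. Now an irreducible separated scheme of finite type that is
surjective over $\Spec\cO_K$, with geometrically irreducible generic fiber, has
a point with values in $\Zb$ (\cite{Rum}; \cite{MB}, Th\'eor\`eme 1.7). So after
enlarging $K$, there is a point of $S_0(\cO_K)$ whose generic point $o$ lies in
$U$.

Let $\ell$ be a general line over $K$ through the image of $o$ in $V$. By
Zariski's theorem, $\pi_1((\ell\cap V)(\C))\to\pi_1(V(\C))$ is surjective. (One
may prescribe a point of $\ell$ in $V$: the general lines through this point
form a fibration that is birational to $V$ and has a section contracted to the
point.) Hence the preimage $B$ of $\ell\cap V$ in $U$ is geometrically connected
and satisfies (a).

Let $t$ be an affine coordinate on $\ell$ vanishing at the image of $o$. Fix
finitely many generators of $\cO(B)$ over $K$ and of $R_0$ over $\cO_K$. Their
expansions $\sum a_it^i$ are algebraic power series. By Eisenstein's theorem,
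after dividing $t$ by a positive integer we have $a_i\in\cO_K$ for all $i\ge1$.
For the generators of $R_0$ we also have $a_0\in\cO_K$, by the choice of $o$.
\end{proof}

Let $(B,o,t)$ be a test curve, let $F=K(B)$ and let $\partial=d/dt$. For a finite
place $v$ of $K$ above $p$, normalized by $|p|_v=1/p$, the formula
$|\sum a_it^i|_v=\max_i|a_i|_v$ defines a discrete absolute value on $F$. Its
valuation ring $\cO_v$ has infinite residue field, and
\begin{equation}\label{eq:gauss}
|\partial y|_v\le|y|_v\qquad\text{for all }y\in F.
\end{equation}

Let $B'\to B$ be a finite \'etale cover with $B'$ geometrically connected, and let
$L=K(B')$. Let $W$ be the set of all extensions $w$ to $L$ of the absolute values
$|\cdot|_v$. We endow $W$ with the measure
$$\nu(\{w\})=\frac{[K_v:\Q_p]}{[K:\Q]}\cdot\frac{[L_w:F_v]}{[L:F]}.$$
Thus $\int_W\log|N|_w\,d\nu=-\log N$ for a positive integer $N$. For each
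$\sigma:K\to\C$, the disc $\{|t|<2\rho\}$ has $[L:F]$ disjoint liftings to
$B'_\sigma(\C)$, which we call the \emph{sheets}. If $\varphi$ is a function on
the union of all sheets, we denote by $\cE(\varphi)$ its mean value over
$\{|t|<\rho\}$ for $dA$, averaged over the $[K:\Q][L:F]$ sheets.

\begin{lemma}\label{product}
Let $y\in L^*$ be a homogeneous polynomial of degree $k$, with coefficients in
$K$, in elements $\partial\log u$ with $u\in\cO(B')^*$. Then
$$\int_W\log|y|_w\,d\nu+\cE(\log|y|)\ge-k\beta.$$
\end{lemma}

\begin{proof}
The sheaf $\Omega_{\bar B'}(\log)$ is the pull-back of $\Omega_{\bar B}(\log)$,
and $y\,dt^{k}$ is a global section of its $k$-th power. Let $z\in\cO(B)$ be the
norm of $y$. Then $z\,dt^{k[L:F]}$ is a non-zero global section of
$\Omega_{\bar B}(\log)^{\otimes k[L:F]}$. Hence $z=at^j+\cdots$ with $a\in K^*$ and
$0\le j\le k[L:F]\chi$.

At a finite place we have $|a|_v\le|z|_v$. For an embedding $\sigma$, the function
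$\log|z/t^j|$ is subharmonic, and the mean of $\log|t|$ on $\{|t|<\rho\}$ is
$\log\rho-1/2$. So $\log|\sigma(a)|$ is at most the mean of $\log|z|$ on this
disc plus $k[L:F]\beta$. It remains to apply the product formula to $a$.
\end{proof}
\end{section}

\begin{section}{Determinants of moving points}\label{dets}

We begin with an algebraic identity, valid over any field of characteristic zero
with a derivation $\partial$.

\begin{definition}
Let $X=\{a_0,\dots,a_k\}$ and $Y=\{b_0,\dots,b_k\}$ be disjoint sets of $k+1$
points of $\PP^1$, with $k\ge1$. We put
$$M(X,Y)=\big(\partial\log[a_i,a_0;b_j,b_0]\big)_{1\le i,j\le k},\qquad
D(X,Y)=\det M(X,Y).$$
\end{definition}

These do not depend on the coordinate $x$ on $\PP^1$. Choose $x$ so that all the
points are finite, and put
$$\phi_i=\frac1{x-a_i}-\frac1{x-a_0},\qquad
\psi_j=\frac1{x-b_j}-\frac1{x-b_0},\qquad f_X=\prod_{a\in X}(x-a).$$
Expanding both sides, we find
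\begin{equation}\label{eq:res}
\partial\log[a_i,a_0;b_j,b_0]
=\sum_{\alpha\in X\cup Y}(\partial\alpha)\Res_\alpha(\phi_i\psi_j\,dx).
\end{equation}
Let $V(X)=\prod_{i<j}(a_j-a_i)$ be the Vandermonde determinant.

\begin{lemma}\label{factor}
The polynomials $f_X\phi_1,\dots,f_X\phi_k$ form a basis of the space of
polynomials of degree $<k$, and
$$D(X,Y)=\pm V(X)V(Y)H,$$
where $H$ depends only on $T=X\cup Y$.
\end{lemma}

\begin{proof}
For $1\le l\le k$, the value of $f_X\phi_i$ at $a_l$ is $f_X'(a_i)$ if $l=i$, and
$0$ otherwise. As $\prod_{i\ge1}f_X'(a_i)=\pm V(X)V(X\setminus\{a_0\})$, the
determinant of the $f_X\phi_i$ in the basis $1,x,\dots,x^{k-1}$ is $\pm V(X)$. By
\eqref{eq:res}, $M(X,Y)$ is the matrix of the bilinear form
$$(G_1,G_2)\mapsto\sum_{\alpha\in T}(\partial\alpha)\,
\frac{G_1(\alpha)G_2(\alpha)}{f_T'(\alpha)}$$
in the bases $(f_X\phi_i)_i$ and $(f_Y\psi_j)_j$. We take for $H$ the determinant
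of this form in the monomial basis.
\end{proof}

In particular $D(X,Y)$ does not depend, up to sign, on the numbering of the
points. We will estimate the geometric mean of the $|D(X,Y)|$ over all partitions
of $T$, by comparing it with the partitions that separate close points.

We use the chordal distance and the spherical probability measure on
$\PP^1(\C)$,
$$\|z,z'\|=\frac{|z-z'|}{\sqrt{(1+|z|^2)(1+|z'|^2)}},\qquad
d\mu=\frac{dA}{\pi(1+|z|^2)^2}.$$
A ball of radius $\varepsilon\le1$ has measure $\varepsilon^2$. We put
$\lambda(z,z')=-\log\|z,z'\|\ge0$.

\begin{lemma}\label{pairs}
Let $T\subset\PP^1(\C)$ be a set of $2m$ points, $m\ge2$. After a M\"obius
transformation, we have $T\subset\C$ and there is a partition of $T$ into $m$
couples with the following properties. Let $\Lambda$ be the mean of $\lambda$ over
the $m$ couples, let $E$ be its mean over all pairs of distinct points of $T$, and
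let $d(\alpha)$ be the chordal distance from $\alpha$ to $T\setminus\{\alpha\}$.
Then
\begin{enumerate}[{\rm (a)}]
\item $\Lambda\ge\frac12\log m-1$;
\item $E\le\frac m{2m-1}\Lambda+\log10$;
\item $\sum_{\alpha\in T}\log(1/d(\alpha))\le4m(\Lambda+\log2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Move $T$ into $\C$. Among the closed Euclidean discs containing at least $m+1$
points of $T$, take one of minimal radius, and make it the unit disc by an affine
transformation. Then a closed chordal ball of radius $1/10$ contains at most $m$
points of $T$. This is clear if the ball does not meet the closed unit disc.
Otherwise it contains a point $z_0$ with $|z_0|\le1$. It then does not contain
$\infty$, and any of its points $z$ satisfies
$|z-z_0|\le\frac{\sqrt2}5(\sqrt2+|z-z_0|)$. So it lies in a Euclidean disc of
radius $3/5$, and we conclude by minimality.

We form the couples by repeatedly removing two closest points among those that
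remain. Let $\ell(\alpha)$ be the distance from $\alpha$ to its partner. By
construction
\begin{equation}\label{eq:greedy}
\|\alpha,\alpha'\|\ge\min(\ell(\alpha),\ell(\alpha'))\qquad
\text{for }\alpha\ne\alpha'.
\end{equation}
When $2j$ points remain and their least distance is $\ell$, the open balls of
radius $\ell/2$ around them are disjoint, so $\ell^2\le2/j$. Hence
$2m\Lambda\ge\log(m!/2^m)$, which gives (a).

For $\varepsilon\in(0,1]$, call $\alpha$ \emph{short} if
$\ell(\alpha)\le2\varepsilon$, and let $Z(\varepsilon)$ be the number of short
points. Suppose that $\alpha\ne\alpha'$, that $\|\alpha,\alpha'\|\le\varepsilon$,
and that $\alpha$ is not short. By \eqref{eq:greedy}, $\alpha'$ is short.
Moreover $\alpha'$ determines $\alpha$, because two points that are not short are
at distance $>2\varepsilon$. So there are at most $Z(\varepsilon)$ such ordered
pairs $(\alpha,\alpha')$.

It follows that at most $2Z(\varepsilon)$ points satisfy
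$d(\alpha)\le\varepsilon$. Integrating over $(0,1]$ against
$d\varepsilon/\varepsilon$, we obtain (c). It also follows that, for
$\varepsilon\le1/10$, the number of ordered pairs of distinct points at distance
$\le\varepsilon$ is at most $(m-1)Z(\varepsilon)+Z(\varepsilon)$. Therefore
$$2m(2m-1)(E-\log10)\le m\int_0^{1/10}Z(\varepsilon)\frac{d\varepsilon}\varepsilon
\le m\sum_{\alpha\in T}\log\frac1{\ell(\alpha)}=2m^2\Lambda,$$
which is (b).
\end{proof}

\begin{proposition}\label{small}
There is an absolute constant $c_0$ with the following property. Let $T$ be a set
of $2m$ holomorphic maps from $\{|t|<1\}$ to $\PP^1(\C)$ with disjoint graphs,
$m\ge2$, and let $\partial=d/dt$. Then, at $t=0$,
$$\binom{2m}m^{-1}\sum_{X\subset T,\ |X|=m}\log|D(X,T\setminus X)|
\le(m-1)\Big(c_0-\frac19\log m\Big).$$
\end{proposition}

\begin{proof}
Put $k=m-1$. All quantities are evaluated at $t=0$, and we apply
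Lemma~\ref{pairs} to the values of the maps at this point. We can suppose that
the factor $H$ of Lemma~\ref{factor} is not zero. Call $X$ a \emph{transversal}
if it contains exactly one point of each couple.
\medskip

{\bf Step (1), reduction to the transversals.} Let $Y=T\setminus X$, and let
$\Sigma(X)$ be the sum of $\lambda$ over the $m(m-1)$ unordered pairs contained in
$X$ or in $Y$. Each point occurs in $m-1$ of these pairs. So by
Lemma~\ref{factor}, $\log|D(X,Y)|+\Sigma(X)$ is independent of $X$. The mean of
$\Sigma(X)$ over all $X$ is $m(m-1)E$. Its mean over the $2^m$ transversals is
$\frac12(m(2m-1)E-m\Lambda)$, because two points that are not partners lie on the
same side for half of the transversals. Hence the mean of $\log|D|$ over all $X$
equals its mean over the transversals plus
\begin{equation}\label{eq:gain}
\frac m2(E-\Lambda)\le\frac m2\log10-\frac{m(m-1)}{2(2m-1)}\Lambda
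\le k\Big(\log10-\frac\Lambda4\Big).
\end{equation}
\medskip

{\bf Step (2), an integral formula.} By S\l odkowski's theorem \cite{Slo}, a
holomorphic motion of a subset of $\PP^1(\C)$ over the unit disc extends to a
holomorphic motion of $\PP^1(\C)$. The latter consists of quasiconformal maps,
whose Beltrami coefficients form a holomorphic map from the disc to the unit ball
of $L^\infty(\C)$, vanishing at $0$ (\cite{BR}). By the Schwarz lemma, its
derivative $\eta$ at $0$ satisfies $\|\eta\|_\infty\le1$. The variation formula
for quasiconformal maps (\cite{Ahl}, Chapter V), together with \eqref{eq:res},
gives
$$\partial\log[a_i,a_0;b_j,b_0]=-\frac1\pi\int_\C\eta\,\phi_i\psi_j\,dA.$$
In a Hilbert space we have
$|\det\langle\xi_i,\xi'_j\rangle|\le\prod\|\xi_i\|\prod\|\xi'_j\|$. So for any
measurable function $\varpi$ that is positive and finite almost everywhere,
\begin{equation}\label{eq:had}
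|D(X,Y)|^2\le\prod_{i=1}^k\frac1\pi\int|\phi_i|^2\varpi\,dA\ \cdot\
\prod_{j=1}^k\frac1\pi\int|\psi_j|^2\varpi^{-1}dA.
\end{equation}
\medskip

{\bf Step (3), choice of the weight.} Let $\gamma=1/216$ and
$\varpi(z)=(\|z,X\|/\|z,Y\|)^\gamma$, where $\|z,X\|$ is the chordal distance from
$z$ to $X$. For $a\in X$ put
$$J(a)=\int\frac{\varpi(z)}{\|z,a\|^2}\,d\mu
\le\int\|z,a\|^{\gamma-2}\,\|z,Y\|^{-\gamma}\,d\mu.$$
On the ball $\|z,a\|\le d(a)/2$ we have $\|z,Y\|\ge d(a)/2$, so this ball
contributes at most $2/\gamma$. We also have $\int\|z,Y\|^{-1}d\mu\le2m$. By
H\"older's inequality, the complement of the ball contributes at most
$$(2m)^\gamma\Big(\int_{d(a)/2}^1
\varepsilon^{\frac{\gamma-2}{1-\gamma}}\,2\varepsilon\,d\varepsilon\Big)^{1-\gamma}
\le\frac2\gamma\Big(\frac{4m}{d(a)}\Big)^\gamma.$$
Thus $J(a)\le\frac4\gamma(4m/d(a))^\gamma$. Number the points so that $d(a_0)$ is
maximal in $X$ and $d(b_0)$ is maximal in $Y$. By the triangle inequality,
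$$\frac1\pi\int|\phi_i|^2\varpi\,dA
=\int\frac{\|a_i,a_0\|^2\,\varpi(z)}{\|z,a_i\|^2\|z,a_0\|^2}\,d\mu
\le2J(a_i)+2J(a_0)\le\frac{16}\gamma\Big(\frac{4m}{d(a_i)}\Big)^\gamma.$$
The same holds for $\psi_j$ and $\varpi^{-1}$, by symmetry. We insert these bounds
in \eqref{eq:had} and use Lemma~\ref{pairs}(c), then Lemma~\ref{pairs}(a) and
$m\le2k$. We get
$$\log|D(X,Y)|\le k\log\frac{16}\gamma+k\gamma\log(4m)+2m\gamma(\Lambda+\log2)
\le k(6\gamma\Lambda+c')$$
with an absolute constant $c'$. As $\frac14-6\gamma=\frac29$, it follows from
\eqref{eq:gain} that the mean of $\log|D|$ over all $X$ is at most
$k(c'+\log10-\frac29\Lambda)$. We conclude with Lemma~\ref{pairs}(a).
\end{proof}
\end{section}

\begin{section}{Configurations over a test curve}\label{configs}

Let us first relate the matrices $M(X,Y)$ to the Kodaira--Spencer map. If $C$ is a
smooth projective curve over a field with a derivation $\partial$, we denote by
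$\kappa(\partial)\in H^1(C,T_C)$ its Kodaira--Spencer class. It pairs with
$H^0(C,\omega_C^{\otimes2})$ by Serre duality.

\begin{lemma}\label{KS}
Let $\pi:C\to\PP^1$ be a Galois cover of degree $d$ in characteristic zero, and let
$a,a',b,b'$ be distinct rational branch points. Then the quadratic differential
\begin{equation}\label{eq:q}
q=\pi^*\Big(\mathrm{dlog}\,\frac{x-a}{x-a'}\cdot\mathrm{dlog}\,\frac{x-b}{x-b'}\Big)
\end{equation}
is regular on $C$, and
$\langle\kappa(\partial),q\rangle=\pm d\cdot\partial\log[a,a';b,b']$, with a sign
that depends only on the conventions.
\end{lemma}

\begin{proof}
We can suppose that the field is algebraically closed and that $\infty$ is not a
branch point. Write $q=\pi^*(\phi\psi\,dx^2)$. It is regular because $\phi\psi\,dx^2$
has simple poles, and $\pi$ is ramified at all the points above them.

Extend $\partial$ to the function field of $C$ by $\tilde\partial x=0$. The
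derivation $\tilde\partial$ is regular away from the ramification points. At a
point above a branch point $\alpha$, the derivation
$\tilde\partial+(\partial\alpha)\frac d{dx}$ is regular, since it kills $x-\alpha$,
which is a power of a formal uniformizer. So, up to sign, $\kappa(\partial)$ is
represented by the principal parts of the vector fields
$(\partial\alpha)\frac d{dx}$ at these points. Its pairing with $q$ is therefore
$\pm d\sum_\alpha(\partial\alpha)\Res_\alpha(\phi\psi\,dx)$, and we apply
\eqref{eq:res}.
\end{proof}

In the rest of this section we fix a test curve $(B,o,t)$ and a cover $B'\to B$,
with the notation of \S~\ref{test}.

\begin{definition}\label{def:conf}
A \emph{configuration} on $B'$ is a finite set $T\subset\PP^1(L)$ such that the
cross-ratio of any four distinct points of $T$ is a unit on $B'$. It is
\emph{non-constant} if one of these cross-ratios is non-constant. Its \emph{rank}
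is the largest $k$ such that $D(X,Y)\ne0$ for some disjoint subsets $X,Y\subset T$
with $k+1$ elements, or $0$ if there is no such $k$.

We say that $T$ has \emph{denominators bounded by} $\delta\ge0$ if there are
functions $\delta_\alpha:W\to[0,\infty)$, for $\alpha\in T$, such that
$\int_W\delta_\alpha\,d\nu\le\delta$ and
$$\log\big|\partial\log[a,a';b,b']\big|_w
\le\tfrac14(\delta_a+\delta_{a'}+\delta_b+\delta_{b'})(w)$$
for all distinct $a,a',b,b'\in T$ and all $w\in W$.
\end{definition}

If we send three points of a configuration to $0,1,\infty$, its points become
morphisms $B'\to\PP^1$ with disjoint graphs. For $u\in L$ we put
$h(u)=\deg(u)/[L:F]$, where $\deg(u)$ is the degree of $u:\bar B'\to\PP^1$.

\begin{lemma}\label{rank}
If $T$ has denominators bounded by $\delta$, then its rank $r$ satisfies
$$r\le\rho^{-9}e^{9(c_0+\beta+\delta)}.$$
\end{lemma}

\begin{proof}
Suppose that $r\ge1$. Let $T'\subseteq T$ be a set of $2r+2$ points such that one
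of the determinants $D(X,T'\setminus X)$, $|X|=r+1$, is non-zero. By
Lemma~\ref{factor}, they are all non-zero. Expanding such a determinant, we find
$$\log|D(X,Y)|_w\le\frac14\sum_{i=1}^r
(\delta_{a_i}+\delta_{a_0}+\delta_{b_i}+\delta_{b_0})(w),$$
whose integral over $W$ is at most $r\delta$. So Lemma~\ref{product} gives
$\cE(\log|D(X,Y)|)\ge-r(\beta+\delta)$.

On each sheet, and at each point $t_0$ with $|t_0|<\rho$, we apply
Proposition~\ref{small} to $T'$ with the parameter $(t-t_0)/\rho$. Averaging over
$X$, we obtain
$$-r(\beta+\delta)\le r\Big(c_0+\log\frac1\rho-\frac19\log(r+1)\Big).\qedhere$$
\end{proof}

\begin{lemma}\label{mean}
Let $T$ be a configuration of rank $r$ with an even number $n\ge6$ of points. Then
the mean of $h([a,a';b,b'])$ over all ordered quadruples of distinct points of $T$
is at most $6\chi r/n$.
\end{lemma}

\begin{proof}
We work over $\C$. The statement is unchanged if we replace $B'$ by a connected
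finite \'etale cover. So we can suppose that there is a smooth hyperelliptic curve
over $B'$, of genus $g=n/2-1$ and branched along $T$, that extends to a stable curve
over $\bar B'$. Let $\mathcal H$ be its Hodge bundle, and let
$$\theta:\mathcal H\otimes\mathcal H\to\Omega_{\bar B'}(\log),\qquad
\omega\otimes\omega'\mapsto\langle\kappa(\partial),\omega\omega'\rangle\,dt$$
be the symmetric form given by the Higgs field.
\medskip

{\bf Step (1).} Choose a partition $T=X\cup Y$ with $|X|=|Y|$. Over $\bar L$, in a
suitable coordinate, the curve has the equation $y^2=f_Xf_Y$. By
Lemma~\ref{factor}, the forms $f_X\phi_i\,dx/y$ and the forms $f_Y\psi_j\,dx/y$ are
two bases of its regular differentials. Their products are $\phi_i\psi_j\,dx^2$. By
Lemma~\ref{KS}, the matrix of $\theta$ in these bases is $\pm2M(X,Y)\,dt$. The minors
of $M(X,Y)$ are determinants $D(X',Y')$ with $X'\subseteq X$ and $Y'\subseteq Y$. So
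$\theta$ has generic rank $r'\le r$.

The kernel $\mathcal N\subseteq\mathcal H$ of the Higgs field is a subbundle of degree
$\le0$ (\cite{Zuo}; \cite{Pet}, \S\S 1--3). The form induced on
$\mathcal H/\mathcal N$ has non-zero determinant, so
$2\deg(\mathcal H/\mathcal N)\le r'[L:F]\chi$. If $r=0$, all cross-ratios are constant
and there is nothing to prove. Otherwise $B'$ dominates
$\PP^1\setminus\{0,1,\infty\}$, so $\chi>0$, and we get
\begin{equation}\label{eq:arakelov}
\deg\mathcal H\le\tfrac12\,r\,[L:F]\,\chi.
\end{equation}
\medskip

{\bf Step (2).} Consider the stable $n$-pointed model of $(\PP^1,T)$ over $\bar B'$. A
node of one of its fibers has a thickness $\tau$, and it divides $T$ into two parts
with $j$ and $n-j$ elements. The Cornalba--Harris identity (\cite{CH}, Proposition
4.7), written in terms of this model, says that $8(n-1)\deg\mathcal H$ is the sum over
all nodes of $\tau j(n-j)$ for even $j$, and of $\tau(j-1)(n-j-1)$ for odd $j$. Hence
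$$\sum_{\text{nodes}}\tau(j-1)(n-j-1)\le8(n-1)\deg\mathcal H.$$
The number of zeros of $[a,a';b,b']$ on $\bar B'$ is the sum of the thicknesses of the
nodes that separate $\{a,b\}$ from $\{a',b'\}$. So the mean degree of the cross-ratios
is
$$\sum_{\text{nodes}}\tau\,\frac{2j(j-1)(n-j)(n-j-1)}{n(n-1)(n-2)(n-3)}
\le\frac{4n}{(n-2)(n-3)}\deg\mathcal H\le\frac{12}n\deg\mathcal H,$$
where we used $j(n-j)\le n^2/4$ and $n\ge6$. We conclude with \eqref{eq:arakelov}.
\end{proof}

\begin{lemma}\label{lower}
Let $I=\int_\C|z(1-z)|^{-4/3}dA$, which is finite. If $T$ has denominators bounded by
$\delta$, then any non-constant cross-ratio $u$ of four points of $T$ satisfies
$$h(u)\ge h_0:=\frac{\pi\rho^2}I\,e^{-2(\beta+\delta)}.$$
\end{lemma}

\begin{proof}
The functions $u$, $1-u$ and $u/(u-1)$ are cross-ratios of the same four points. The
product of their logarithmic derivatives is
$$y=-\frac{(\partial u)^3}{u^2(1-u)^2}\ne0,$$
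so $\int_W\log|y|_w\,d\nu\le3\delta$. On each sheet, $|y|^{2/3}dA$ is the pull-back by
$u$ of $|z(1-z)|^{-4/3}dA$. The sheets above a given embedding of $K$ are disjoint, so
$\cE(|y|^{2/3})\le I\,h(u)/(\pi\rho^2)$. By Lemma~\ref{product} and the concavity of the
logarithm,
$$-3\beta\le3\delta+\frac32\log\frac{I\,h(u)}{\pi\rho^2}.\qedhere$$
\end{proof}

\begin{theorem}\label{config}
There is an absolute constant $c_1$ such that a non-constant configuration on $B'$,
with denominators bounded by $\delta$, has at most
$$c_1\,\chi\,\rho^{-11}e^{11\beta}\,e^{11\delta}$$
points. In particular, the bound depends neither on $B'$ nor on $K$.
\end{theorem}

\begin{proof}
Let $T$ be the configuration, of rank $r$. Choose any three points of $T$ and send them
to $0,1,\infty$. Let $T_0\subset T$ be the set of points that are then constant. As $T$
is non-constant, it contains a point $u\notin T_0$. This is a non-constant cross-ratio,
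and it maps $B'$ to $\PP^1\setminus T_0$. By the Riemann--Hurwitz formula,
$(|T_0|-2)h(u)\le\chi$. So $\chi\ge1$, and $|T_0|-3\le\chi/h_0$ by Lemma~\ref{lower}. In
other words, for each triple there are at most $\chi/h_0$ fourth points that give a
constant cross-ratio.

Let $T'\subseteq T$ be a subset of even cardinality $n\ge|T|-1$. Suppose that $n\ge6$
and $n-3\ge2\chi/h_0$. Then at least half of the quadruples of $T'$ have a non-constant
cross-ratio. Since $T'$ has rank at most $r$, Lemmas~\ref{mean} and \ref{lower} give
$h_0/2\le6\chi r/n$. So in all cases
$$n\le\max\big(6,\ 3+2\chi/h_0,\ 12\chi r/h_0\big).$$
It remains to insert the value of $h_0$ and the bound of Lemma~\ref{rank}.
\end{proof}
\end{section}

\begin{section}{Stable curves and binary forms}\label{proofs}

We now fix $U$ and $(B,o,t)$ as in Proposition~\ref{exists}. They depend only on $S$. For
each curve or form under consideration, we are free to enlarge $K$, as this does not
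change $\chi$, $\rho$ and $\beta$. By Proposition~\ref{exists}(b), the homomorphism
$R_0\to F$ takes its values in $\cO_v$ for every finite place $v$.

\begin{lemma}\label{restrict}
Let $U'\to U$ be a geometrically connected finite \'etale cover. Then $B'=B\times_UU'$ is
geometrically connected, and a non-constant unit on $U'$ restricts to a non-constant unit
on $B'$.
\end{lemma}

\begin{proof}
By Proposition~\ref{exists}(a), $B'(\C)$ is connected and
$\pi_1(B'(\C))\to\pi_1(U'(\C))$ is surjective. A non-constant unit has a zero or a pole
along some boundary divisor of a smooth completion of $U'$. So it induces a non-trivial
homomorphism $\pi_1(U'(\C))\to\pi_1(\C^*)$, which remains non-trivial on $\pi_1(B'(\C))$.
\end{proof}

The next lemma holds in all residue characteristics, including those that divide $d$.

\begin{lemma}\label{integral}
Let $C$ be a smooth curve of genus $g\ge2$ over $F$ with a stable model $\cC$ over
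$\cO_v$. Let $L$ be a finite extension of $F$, and let $\pi:C_L\to\PP^1_L$ be a Galois
cover of degree $d$. Then for any distinct rational branch points $a,a',b,b'$ and any
extension $w$ of $|\cdot|_v$ to $L$, we have
$$\big|d\cdot\partial\log[a,a';b,b']\big|_w\le1.$$
\end{lemma}

\begin{proof}
The stack $\overline{\mathcal M}_g$ is smooth over $\Z$, its boundary is a relative
divisor with normal crossings, and the Kodaira--Spencer map identifies
$\Omega^1_{\overline{\mathcal M}_g/\Z}(\log)$ with the direct image of
$\omega^{\otimes2}$ on the universal curve (\cite{DM}, \S 1 and Theorem 5.2; \cite{Kat}).
In an \'etale chart, this sheaf is locally generated by forms $dy/y$ with $y$ invertible
outside the boundary. The classifying map of $\cC$ lifts to such a chart over an
unramified extension $\cO'$ of $\cO_v$. The derivation $\partial$ preserves $\cO'$, and a
uniformizer of $\cO_v$ is one of $\cO'$. So by \eqref{eq:gauss}, $\partial\log y\in\cO'$
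for all non-zero $y\in\Frac(\cO')$. It follows that
\begin{equation}\label{eq:int}
\big\langle\kappa(\partial),H^0(\cC,\omega_{\cC/\cO_v}^{\otimes2})\big\rangle
\subseteq\cO_v.
\end{equation}

Let $\cO_w$ be the valuation ring of $w$ and let $\cC'=\cC\otimes\cO_w$. This is a normal
scheme, smooth over $\cO_w$ at the generic points of its closed fiber. At such a point,
any non-zero rational function is the product of a unit by an element of $L^*$, so its
relative logarithmic differential is regular. The quadratic differential $q$ of
\eqref{eq:q} is a product of two logarithmic differentials, and it is regular on $C_L$.
Hence
$$q\in H^0(\cC',\omega_{\cC'/\cO_w}^{\otimes2})
=H^0(\cC,\omega_{\cC/\cO_v}^{\otimes2})\otimes\cO_w.$$
By \eqref{eq:int}, $\langle\kappa(\partial),q\rangle\in\cO_w$, and we conclude with
Lemma~\ref{KS}.
\end{proof}

\begin{theorem}\label{main}
Consider the non-isotrivial stable curves $\cC\to S$, of any genus $g\ge2$, that are
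smooth over $S_{\Qb}$.
\begin{enumerate}[{\rm (1)}]
\item Only finitely many of them are hyperelliptic, up to isomorphism of the generic
fibers.
\item There is a constant $c$, depending only on $S$, such that $g\le c\,d^{12}$ whenever
the geometric generic fiber is a Galois cover of $\PP^1$ of degree $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with (2). Enlarging $K$, we can suppose that $\cC$ comes from a stable curve
over $S_0$. Let $G$ be the group of the cover. The automorphism scheme of $\cC_U$ is
finite and unramified over the normal scheme $U$. So $G$ acts on $\cC_{U'}$, faithfully
on each fiber, for some connected finite \'etale cover $U'\to U$. As we are in
characteristic zero, the quotient is a smooth curve of genus $0$ over $U'$, its formation
commutes with base change, and the branch locus is finite \'etale over $U'$. After
enlarging $U'$ and $K$, we can suppose that $U'$ is geometrically connected, that the
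quotient is $\PP^1_{U'}$, and that the branch locus consists of $n$ disjoint sections.

The cross-ratios of these sections are units on $U'$. They are not all constant, because
a cover of $\PP^1$ with branch points in $\PP^1(\Qb)$ can be defined over $\Qb$. By
Lemma~\ref{restrict}, the sections restrict to a non-constant configuration on
$B'=B\times_UU'$.

The pull-back of $\cC$ to $F$ is smooth, and it has a stable model over each $\cO_v$. By
Lemma~\ref{integral}, the configuration has denominators bounded by $\log d$, with
$\delta_\alpha(w)=-\log|d|_w$. Theorem~\ref{config} gives $n\le c\,d^{11}$. Finally,
$2g-2\le d(n-2)$ by the Riemann--Hurwitz formula, so $g\le dn$.
\medskip

Let us prove (1). By (2) with $d=2$, the genus is bounded. For each genus there are only
finitely many non-isotrivial smooth curves over $B_\C$, by the theorem of Parshin and
Arakelov (\cite{Par}, \cite{Ara}). The restriction of $\cC$ to $B_\C$ is one of them, since
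its Weierstrass points form a non-constant configuration. So it is enough to see that this
restriction determines the generic fiber of $\cC$.

Suppose that two such curves have isomorphic restrictions to $B_\C$. By
Proposition~\ref{exists}(a), the induced isomorphism of the polarized local systems of
first cohomology groups extends to $U(\C)$. It respects the Hodge structures at one point,
hence everywhere (\cite{Del}, 4.1.3). So the polarized Jacobians are isomorphic over
$U_\C$, and by Torelli's theorem the two curves are isomorphic over $\C(U)$. Their scheme
of isomorphisms is finite over $\Qb(U)=\Frac(R)$, and this field is algebraically closed in
$\C(U)$. Hence they are isomorphic over $\Frac(R)$.
\end{proof}

\begin{theorem}\label{forms}
There is a constant $c$, depending only on $S$, with the following property. Let $f$ be a
non-isotrivial binary form of degree $n$ over $R$ whose discriminant divides, in $R$, a
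positive integer $N$. If $f$ is irreducible over $\Frac(R)$, or if $N=1$, then
$$n\le c\,N^{44/n}.$$
\end{theorem}

\begin{proof}
Enlarging $K$, we can suppose that $f$ and $N/\disc f$ are defined over $R_0$. The zero
locus of $f$ is finite \'etale over $U$. We can suppose that it splits over a geometrically
connected Galois \'etale cover $U'\to U$. By Lemma~\ref{restrict}, the roots of $f$ define a
non-constant configuration $T$ on $B'=B\times_UU'$. The extension $L/F$ is Galois, and its
group acts transitively on $T$ when $f$ is irreducible.

For $w\in W$, let
$$\|(x:z),(x':z')\|_w=\frac{|xz'-x'z|_w}{\max(|x|_w,|z|_w)\max(|x'|_w,|z'|_w)}\le1,$$
and put $\epsilon_\alpha(w)=-\sum_{\alpha'\ne\alpha}\log\|\alpha,\alpha'\|_w$ for
$\alpha\in T$. The coefficients of $f$ are $w$-integral, so Gauss's lemma gives
\begin{equation}\label{eq:eps}
\sum_{\alpha\in T}\epsilon_\alpha(w)\le-\log|\disc f|_w\le-\log|N|_w.
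\end{equation}

Fix $w$ above $v$. The residue field of $\cO_v$ is infinite. So after a change of variables
in $\mathrm{SL}_2(\cO_v)$, which preserves the distances and the cross-ratios, $T$ is the set
of roots of a monic polynomial $f_1\in\cO_v[x]$. Then
$|f_1'(\alpha)|_w=e^{-\epsilon_\alpha(w)}$. Differentiating the relation $f_1(\alpha)=0$ and
using \eqref{eq:gauss}, we get $\log|\partial\alpha|_w\le\epsilon_\alpha(w)$. We also have
$-\log|\alpha-\alpha'|_w\le\min(\epsilon_\alpha(w),\epsilon_{\alpha'}(w))$. Therefore
$$\log|\partial\log(\alpha-\alpha')|_w\le\epsilon_\alpha(w)+\epsilon_{\alpha'}(w),$$
and the local inequalities of Definition~\ref{def:conf} hold with
$\delta_\alpha=4\epsilon_\alpha$.

If $N=1$, all the $\epsilon_\alpha$ vanish by \eqref{eq:eps}. If $f$ is irreducible, then
$\int_W\epsilon_\alpha\,d\nu$ is independent of $\alpha$, because $\nu$ is invariant under
the Galois group. By \eqref{eq:eps}, it is at most $\frac1n\log N$. In both cases $T$ has
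denominators bounded by $\frac4n\log N$, and we apply Theorem~\ref{config}.
\end{proof}

\begin{corollary}
Let \eqref{eq:W} be a Weierstrass equation over $R$ of a non-isotrivial curve of genus
$g\ge2$, with discriminant $\Delta$.
\begin{enumerate}[{\rm (1)}]
\item If $\Delta$ is invertible, then $g$ is bounded in terms of $S$.
\item If $\Delta$ divides a positive integer $N$, and if the binary form of degree $2g+2$
defined by $4P+Q^2$ is irreducible over $\Frac(R)$, then
$$\log N\ge\tfrac1{22}\,g\log g-c\,g,$$
where $c$ depends only on $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) the equation defines a smooth curve over $S$, and Theorem~\ref{main} applies.
For (2), the discriminant of the binary form is $2^{4(g+1)}\Delta$ (\cite{L_Tr}, \S 2), and
we apply Theorem~\ref{forms} with $n=2g+2$.
\end{proof}
\end{section}

\begin{section}{Examples}\label{examples}

The bound on the genus in Theorem~\ref{main} has to depend on $S$, as one sees by taking for
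$S$ the space of all Weierstrass equations of a given genus with invertible discriminant. We
show here that each hypothesis of the theorem is needed.

\begin{proposition}
There are stable hyperelliptic curves of unbounded genus of each of the following types:
\begin{enumerate}[{\rm (a)}]
\item non-isotrivial and smooth over $\Z[1/2][s,1/s(1-s)]$;
\item defined over $\Z$ (hence isotrivial), and smooth over $\Q$;
\item non-isotrivial over $\Z[s]$, with singular fibers in characteristic zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $k\ge2$, the equation $y^2=x(x-1)(x^{2^k}-s)$ has genus $2^{k-1}$ and invertible
discriminant. The cross-ratio of $0$, $1$, $s^{1/2^k}$ and $-s^{1/2^k}$ is not constant.

(b) and (c). Let $n=2g+1$ and consider the equation
$$y^2+y=x^n+x+(n-1)s$$
over $\Z[s]$. Its fibers in characteristic $2$ are smooth. In any other characteristic it
becomes $y^2=f(x)$ with $f=4x^n+4x+4(n-1)s+1$. A root $x$ of multiplicity at least $3$ would
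satisfy $nx^{n-1}+1=0$ and $n(n-1)x^{n-2}=0$. This forces $n=1$ in the field and
$x^{n-1}=-1$, whence $f(x)=1$, a contradiction. So all the fibers are irreducible with at
most nodes, and the curve is stable over $\Z[s]$. In characteristic zero it has both smooth
and nodal fibers, so it is not isotrivial. This gives (c). Specializing $s$ to an integer at
which the fiber is smooth over $\Q$, we get (b).
\end{proof}

\begin{example}\label{dickson}
Let $R=\Zb[s,1/(s^2-4)]$. For odd $n\ge5$, let $D_n\in\Z[x]$ be the polynomial defined by
$D_n(z+z^{-1})=z^n+z^{-n}$. Then $D_n(x)-s$ is irreducible, and its discriminant is
$\pm n^n(s^2-4)^{(n-1)/2}$. It is not isotrivial, because at $s=2$ it acquires at least two
distinct double roots, so that one of its cross-ratios degenerates. Here we can take
$N=n^n$, so $N^{1/n}=n$. Thus the best possible exponent in Theorem~\ref{intro2} lies
between $1/44$ and $1$.
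\end{example}
\end{section}

\end{document}
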